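\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Hom}{Hom}

\title[Singular Manakov Pencils and Quiver Varieties]{Singular Manakov Pencils and Integrable Systems on Quiver Varieties and Character Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Nakajima quiver variety and every multiplicative quiver variety is completely integrable by means of explicit regular functions, for any quiver, dimension vector and parameters. The same holds for the $GL(n,\C)$ and $SL(n,\C)$ character varieties of any oriented surface of negative Euler characteristic, with arbitrary conjugacy classes on the boundary. The integrals are the Manakov integrals of a chain of matrix pencils. They are complete on every symplectic leaf, and all their level sets, including the singular ones, are Lagrangian.
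\end{abstract}

\maketitle

\section{Introduction}

Quiver varieties were introduced by Nakajima in 1994 \cite{Na}. It soon turned out that the simplest of them are phase spaces of classical integrable systems. The quiver with one loop gives the Calogero--Moser system, and star-shaped quivers give Gaudin systems. The multiplicative version, due to Crawley-Boevey and Shaw \cite{CBS}, contains the Ruijsenaars--Schneider systems and the moduli spaces of local systems on a punctured sphere. In this paper we show that integrability does not depend on the shape of the quiver.

\subsection{Liouville Integrability}
All varieties and groups are complex algebraic. Let $S$ be a smooth connected symplectic variety. A set $\cL$ of regular functions on $S$ is a {\it complete commutative set} if its members Poisson commute and $\frac12\dim S$ of them are independent. Each member of $\cL$ then defines a Liouville integrable system.

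Completeness concerns only generic level sets. We call a complete commutative set {\it Lagrangian} if every irreducible component of every common level set has dimension $\frac12\dim S$ and the symplectic form vanishes on its smooth part.

On a Poisson variety both properties can be asked of each symplectic leaf. Completeness on generic leaves does not imply completeness on the others.

\subsection{Quiver Varieties}
Let $Q$ be a finite quiver, with loops and multiple arrows allowed. Attach a space $\C^{n_i}$ to each vertex $i$, and a pair of linear maps
$$
x_\alpha:\C^{n_i}\to\C^{n_{i'}},\qquad y_\alpha:\C^{n_{i'}}\to\C^{n_i}
$$
to each arrow $\alpha:i\to i'$. The group $G=\prod_i GL(n_i)$ acts on these data.

Place the matrix $x_\alpha y_\alpha$ at the head of $\alpha$ and the matrix $-y_\alpha x_\alpha$ at its tail. Let $\Phi_{i1},\dots,\Phi_{id_i}$ be the matrices placed at the vertex $i$, in a fixed order. The {\it Nakajima quiver variety} is the GIT quotient by $G$, with respect to any character, of the set
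\begin{equation}\label{add}
\Phi_{i1}+\dots+\Phi_{id_i}=q_i \qquad\text{for all } i,
\end{equation}
where the $q_i$ are given scalars. Framed quiver varieties are included, since a framing can be replaced by one more vertex with $n_i=1$ \cite{CB}.

For the {\it multiplicative quiver variety} one requires $\det(1+x_\alpha y_\alpha)\ne0$, uses the matrices $1+x_\alpha y_\alpha$ and $(1+y_\alpha x_\alpha)^{-1}$, and replaces (\ref{add}) by
\begin{equation}\label{mult}
\Phi_{i1}\cdots\Phi_{id_i}=q_i \qquad\text{for all } i.
\end{equation}
Its Poisson structure was constructed by Van den Bergh \cite{VdB}; see also Yamakawa \cite{Ya}.

\subsection{Character Varieties}
Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $k$ boundary circles, $2g-2+k>0$, and let $G_0$ be $GL(n)$ or $SL(n)$. The {\it character variety} $\Hom(\pi_1\Sigma,G_0)/\!/G_0$ carries the Atiyah--Bott--Goldman Poisson structure. Its symplectic leaves are the connected components of the sets of semisimple representations with given boundary conjugacy classes and a given type of stabilizer.

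By Goldman \cite{Go}, the traces along the curves of a pants decomposition commute. They are complete for $SL(2)$. For $SL(n)$ and a closed surface they give only $(3g-3)(n-1)$ of the required $(g-1)(n^2-1)$ functions.

\subsection{The Integrability Problem}

\begin{problem}\label{P}
Does every quiver variety, additive or multiplicative, carry a complete commutative set of regular functions? Does every symplectic leaf of a character variety of $GL(n)$ or $SL(n)$?
\end{problem}

For Nakajima varieties the question is usually traced to Nekrasov \cite{Ne}. The answers known to us concern special quivers.
\begin{itemize}
\item Framed cyclic quivers were treated by Chalykh and Silantyev \cite{CS}, and in the multiplicative case by Chalykh and Fairon \cite{CF,Fa}.
\item Fisher and Rayan \cite{FR} proved integrability of hyperpolygon spaces of rank at most three. Further star-shaped quivers are accessible through parabolic Hitchin systems \cite{BKV,SWW}.
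\item Rayan and Schaposnik \cite{RS} treated comet-shaped quivers, under assumptions on the flag types.
\end{itemize}

For character varieties, Alekseev \cite{Al} obtained commuting Hamiltonians from a transfer matrix, and Arthamonov and Reshetikhin \cite{AR} constructed superintegrable systems. Kenyon and Ovenhouse \cite{KO} obtained Liouville integrable systems for $GL(n)$ from the dimer systems of Goncharov and Kenyon \cite{GK}, for a range of surfaces with at least three punctures. That range contains the pair of pants, so for generic leaves one can also glue their system with Goldman's functions. To our knowledge, arbitrary conjugacy classes, singular leaves and singular level sets have not been treated.

The difficulty in the general case is degeneracy. The matrices $\Phi_{ij}$ may have multiple eigenvalues and Jordan blocks at every point of a leaf, and the associated spectral curves may all be reducible or nonreduced.

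\subsection{Singular Manakov Pencils}
Manakov's integrals of the $n$-dimensional rigid body are the functions $\tr(M+\lambda A)^l$ \cite{Ma}. They become dependent when $A$ has multiple eigenvalues. Dragovi\'c, Gaji\'c and Jovanovi\'c \cite{DGJ}, using Bolsinov's criterion \cite{Bol}, proved that the loss is exactly compensated by the Noether integrals of the symmetry group of $A$. They deduced that the Manakov integrals alone are complete after reduction by this group, even when the reduced space consists of singular matrices.

We prove a similar result, with pencils at every vertex of the quiver. Put
\begin{equation}\label{partial}
P_{ij}=\Phi_{i1}+\dots+\Phi_{ij}\qquad\text{or}\qquad P_{ij}=\Phi_{i1}\cdots\Phi_{ij}
\end{equation}
in the additive and the multiplicative case, with $P_{i0}=0$ and $P_{i0}=1$ respectively. Our integrals are
\begin{equation}\label{L}
\cL=\{\tr(P_{ij}+\lambda P_{i,j-1})^l \mid \text{all } i,\ 1\le j\le d_i,\ 1\le l\le n_i,\ \lambda\in\C\}.
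\end{equation}
The Noether integrals are the left sides of (\ref{add}) and (\ref{mult}), and the reduction fixes them. We prove that {\it $\cL$ is a Lagrangian complete commutative set on every symplectic leaf}. This answers Problem \ref{P} affirmatively.

The proof in \cite{DGJ} examines the singular members of a pencil of Poisson brackets at a generic point. Here no genericity is available. We therefore attach a two-form to the matrix $M+\lambda A$ and show that it has no pole at the singular values of $\lambda$.

Several ingredients come from elsewhere. Partial sums are used in the bending flows of Kapovich and Millson \cite{KM} and in their extension by Falqui and Musso \cite{FM}. Placing a Lax matrix at each vertex is in the spirit of Nekrasov's Hitchin systems on nodal curves. Proving isotropy by triangularization follows Ginzburg \cite{Gi}, and the additive half of Theorem \ref{T1} is a version of the isotropy of Hitchin fibres. The relation between the Goldman form and the group $K_2$ is explained by Fock and Goncharov \cite{FG}.

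\subsection{Outline of the Paper}
Section 2 proves two identities between two-forms on an arbitrary level set of the Manakov integrals. Section 3 deduces a general integrability theorem for Hamiltonian and quasi-Hamiltonian reductions. Section 4 applies it to quiver varieties and character varieties. The Appendix recalls the symplectic structure on the strata of a singular reduction.

\section{Level Sets of Manakov Integrals}

\subsection{Isospectral Matrices}
Let $K\subset E$ be fields of characteristic zero. We call the elements of $K$ {\it constants}, and $d$ denotes the differential on the forms $\Omega^\bullet_{E/K}$. The basic example is $K=\C$, $E=\C(Z)$, where a matrix over $E$ is a family of matrices parametrized by an irreducible variety $Z$.

For $a,b\in GL(n,E)$ put
$$
\theta_a=a^{-1}da,\qquad \bar\theta_a=da\,a^{-1},\qquad c(a,b)=\tfrac12\tr(\theta_a\wedge\bar\theta_b).
$$
The relations $\theta_{ab}=b^{-1}\theta_ab+\theta_b$ and $\bar\theta_{ab}=\bar\theta_a+a\bar\theta_ba^{-1}$ show that $c$ is a group cocycle. Hence
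$$
(a,\alpha)(b,\beta)=(ab,\ \alpha+\beta+c(a,b))
$$
defines a central extension $\widetilde{GL}(n,E)$ of $GL(n,E)$ by $\Omega^2_{E/K}$. Since $\tr(\theta_a\wedge\theta_a)=0$, we have $(a,0)^{-1}=(a^{-1},0)$.

Call $a\in\gl(n,E)$ {\it isospectral} if all its eigenvalues are constants. Then $a=hth^{-1}$, where $h\in GL(n,E)$ and $t$ is upper triangular with constant diagonal. Define
\begin{equation}\label{kappa}
\varkappa(a)=-d\tr(t\,\theta_h).
\end{equation}
If $a$ is invertible, define also $\varpi(a)$ by $(h,0)(t,0)(h,0)^{-1}=(a,\varpi(a))$, that is,
\begin{equation}\label{varpi}
\varpi(a)=c(h,t)+c(ht,h^{-1}).
\end{equation}

\begin{lemma}\label{well}
The forms $\varkappa(a)$ and $\varpi(a)$ do not depend on the choice of $h$ and $t$.
\end{lemma}

\begin{proof}
Consider the change $(h,t)\mapsto(hu,u^{-1}tu)$. If $u$ is a permutation matrix, it does not affect the right sides of (\ref{kappa}) and (\ref{varpi}).

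Let $u$ be upper triangular. Then $\tr(t\theta_h)$ changes by the closed form $\sum_i t_{ii}\,du_{ii}/u_{ii}$. Further, $t'=u^{-1}tu$ is upper triangular with constant diagonal, so $\theta_t$ and $\bar\theta_{t'}$ are strictly upper triangular. Thus $c(t,u)=c(u,t')=0$ and $(t,0)(u,0)=(u,0)(t',0)$. So both forms are again unchanged.

Now let $h_1,h_2$ both triangularize $a$. By the Bruhat decomposition, $h_2u_2=h_1u_1w$ with $u_1,u_2$ upper triangular and $w$ a permutation matrix. The two cases above finish the proof.
\end{proof}

For a nonzero constant $s$ we have
\begin{equation}\label{scale}
\varkappa(sa)=s\varkappa(a),\qquad\varpi(sa)=\varpi(a).
\end{equation}
Both forms vanish on isospectral matrices with constant entries.

Suppose that $E=\C(Z)$ and that $a$ maps $Z$ to a single conjugacy class. Then $t$ can be taken to be the constant Jordan form of $a$, which gives $\varkappa(a)=\tr(t\,\theta_h\wedge\theta_h)$ and $\varpi(a)=-\frac12\tr(\theta_h\wedge t\theta_ht^{-1})$. These are the pull-backs of the standard forms on the class, whose values on the tangent vectors $[\xi,a]$, $[\eta,a]$ are
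\begin{equation}\label{class}
\tr(a[\xi,\eta])\qquad\text{and}\qquad\tfrac12\tr(\eta\,a\xi a^{-1}-\xi\,a\eta a^{-1}).
\end{equation}

\subsection{Identities for Singular Pencils}
In the next theorem nothing is assumed about the spectral curve or the Jordan forms.

\begin{theorem}\label{T1}
Let $F$ be a finitely generated field over $K=\C$, and let $M,A\in\gl(n,F)$ satisfy
\begin{equation}\label{const}
\det(M+\lambda A-\mu)\in\C[\lambda,\mu].
\end{equation}

{\rm (i)} The matrices $M$, $A$ and $B=M-A$ are isospectral, and
$$
\varkappa(M)=\varkappa(A)+\varkappa(B).
$$

{\rm (ii)} If $M$ and $A$ are invertible, then $B=A^{-1}M$ is isospectral, and
$$
\varpi(M)=\varpi(A)+\varpi(B)+c(A,B).
$$
\end{theorem}

\begin{proof}
Setting $\lambda=0$ or $\lambda=-1$ in (\ref{const}), or taking the terms of total degree $n$, we see that $M$, $M-A$ and $A$ are isospectral. In case (ii), setting $\mu=0$ gives $\det A\cdot\det(B+\lambda)\in\C[\lambda]$, so $B$ is isospectral.

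\smallskip
{\it The curve.} Let $K'=\C(\Gamma)$ be the splitting field over $\C(\lambda)$ of (\ref{const}), viewed as a polynomial in $\mu$. Here $\Gamma$ is a smooth connected projective curve. Let $E$ be the function field of the curve $\Gamma_F$ obtained by extending scalars to $F$. We work in $E$, with $K'$ as the field of constants. The matrix $L=M+\lambda A$ is then isospectral.

Choose a transcendence basis $z_1,\dots,z_m$ of $F$ over $\C$. The derivations $\partial/\partial z_r$ extend to $E$ so as to annihilate $K'$, and the $dz_r$ are a basis of $\Omega^1_{E/K'}$. The local ring $\cO_p$ of a closed point $p\in\Gamma_F$ is a localization of $F\otimes\C[V]$ for an affine open set $V\subset\Gamma$. It is therefore preserved by these derivations. Call a form {\it regular at $p$} if its coefficients with respect to the $dz_r$ lie in $\cO_p$.

There are two kinds of closed points.
\begin{itemize}
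\item A {\it fixed point} comes from a point of $\Gamma(\C)$. Its residue field is $F$, and it has a uniformizer $\tau\in K'$. Since $d\tau=0$, evaluation at $p$ commutes with $d$. All points over $\lambda\in\C\cup\{\infty\}$ are fixed.
\item A {\it moving point} lies over the generic point of $\Gamma$. All nonzero elements of $K'$ are units there.
\end{itemize}

Let $a\in\gl(n,\cO_p)$ be isospectral. Intersecting an $a$-invariant flag in $E^n$ with $\cO_p^n$, we can write $a=hth^{-1}$ with $h\in GL(n,\cO_p)$. Then $t$ has entries in $\cO_p$. If $p$ is fixed, the diagonal of $t(p)$ lies in $\C$. Formulas (\ref{kappa}), (\ref{varpi}) and Lemma \ref{well} now give the following rule.

\begin{itemize}
\item[$(*)$] The form $\varkappa(a)$ is regular at $p$, and if $p$ is fixed, its value there is $\varkappa(a(p))$. The same holds for $\varpi(a)$ if $a\in GL(n,\cO_p)$.
\end{itemize}
The Jordan type of $a(p)$ may differ from that of $a$.

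\smallskip
{\it Proof of} (i). The Galois group of $E$ over $F(\lambda)$ preserves $K'$, commutes with $d$ and fixes $L$. By Lemma \ref{well} it fixes $\varkappa(L)$, so the coefficients of $\varkappa(L)$ lie in $F(\lambda)$. By $(*)$ they are polynomials in $\lambda$, and the value at $\lambda=0$ is $\varkappa(M)$.

By (\ref{scale}) and $(*)$, the form $\lambda^{-1}\varkappa(L)=\varkappa(A+\lambda^{-1}M)$ is regular at infinity, with value $\varkappa(A)$. Hence
$$
\varkappa(L)=\varkappa(M)+\lambda\varkappa(A).
$$
Evaluation at $\lambda=-1$ gives (i).

\smallskip
{\it Proof of} (ii). Now $L=A(B+\lambda)$. For $a,b\in GL(n,E)$ such that $a$, $b$ and $ab$ are isospectral, put
$$
\Delta(a,b)=\varpi(a)+\varpi(b)+c(a,b)-\varpi(ab).
$$
We claim that $\Delta=\Delta(A,B+\lambda)$ is regular at every closed point $p$.

If $p$ is moving, then $\lambda\in\cO_p$ and $\det(B+\lambda)\in K'$ is a unit. So $A$, $B+\lambda$ and $L$ lie in $GL(n,\cO_p)$, and $(*)$ applies.

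If $p$ is fixed, $L$ may degenerate at $p$. However, by Lemma \ref{K2} below, $\Delta$ is a sum of forms $\frac{dr}{r}\wedge\frac{ds}{s}$ with $r,s\in E^\times$. Write $r=\tau^er_0$ with $r_0$ a unit of $\cO_p$. Then $dr/r=dr_0/r_0$ is regular at $p$, and so is $ds/s$. This proves the claim.

The curve $\Gamma_F$ is projective and geometrically connected, so the coefficients of $\Delta$ lie in $F$. By $(*)$, the value of $\Delta$ at a point over $\lambda=0$ is $\Delta(A,B)$. By (\ref{scale}) we also have $\Delta=\Delta(A,1+\lambda^{-1}B)$, so its value at a point over $\lambda=\infty$ is $\Delta(A,1)=0$. Therefore $\Delta(A,B)=0$.
\end{proof}

\begin{lemma}\label{K2}
Let $K\subset E$ be any fields of characteristic zero. If $a,b,ab\in GL(n,E)$ are isospectral, then $\Delta(a,b)$ lies in the additive group $\Lambda$ generated by the forms $\frac{dr}{r}\wedge\frac{ds}{s}$, $r,s\in E^\times$.
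\end{lemma}

\begin{proof}
Replace $a$ by $\diag(a,\det a^{-1},1,1,\dots)$, and likewise $b$. The new entries are constants, so $c$ and $\varpi$ do not change. Thus we may assume that $a$ and $b$ lie in the stable group $SL(E)$.

We use the following facts from \cite[\S\S5, 8, 9]{Mi}. The Steinberg group $St(E)$ has generators $x_{ij}(r)$, $i\ne j$, $r\in E$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\ne l),\\
[x_{ij}(r),x_{kl}(s)]=1\quad (j\ne k,\ i\ne l).
\end{gather*}
It maps onto $SL(E)$ by sending $x_{ij}(r)$ to the elementary matrix $e_{ij}(r)$. For a field $E$, the kernel $K_2(E)$ is generated by the commutators of lifts of the matrices $D=\diag(r,r^{-1},1)$ and $D'=\diag(s,1,s^{-1})$.

The matrices in any one of the relations become upper unitriangular after a permutation of the basis, and $c$ vanishes on the unitriangular group. Hence $x_{ij}(r)\mapsto(e_{ij}(r),0)$ defines a homomorphism $St(E)\to\widetilde{GL}(E)$. It sends the above commutator to
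$$
c(D,D')-c(D',D)=\frac{dr}{r}\wedge\frac{ds}{s}.
$$
So it induces a homomorphism $\sigma:SL(E)\to\widetilde{GL}(E)/\Lambda$ which splits the projection.

Let $t\in SL(E)$ be upper triangular with constant diagonal. It is the product of a constant diagonal matrix and a unitriangular one. The first factor is a product of constant elementary matrices, and the second is a product of upper elementary matrices. Hence $\sigma(t)=(t,0)$.

An isospectral $a\in SL(E)$ can be written as $hth^{-1}$ with $h\in SL(E)$, after rescaling a column of $h$. Therefore $\sigma(a)=(a,\varpi(a))$ modulo $\Lambda$. The equality $\sigma(a)\sigma(b)=\sigma(ab)$ now says that $\Delta(a,b)\in\Lambda$.
\end{proof}

\section{Integrability on Reduced Spaces}

\subsection{Fusion and Reduction}
Take finitely many groups $G_i$, each equal to $GL(n_i)$ or $SL(n_i)$, and integers $d_i\ge0$. Let
$$
G=\prod_iG_i\ \subset\ H=\prod_iG_i^{d_i}
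$$
be the diagonal embedding. Lie algebras are identified with their duals by the trace form.

Let $W$ be a smooth $H$-variety with an invariant two-form $\omega_0$ and an equivariant moment map with components $\Phi_{ij}$, $1\le j\le d_i$. In the {\it additive case}, $W$ is a symplectic Hamiltonian $H$-variety and $\Phi_{ij}$ takes values in $\g_i$. In the {\it multiplicative case}, $W$ is quasi-Hamiltonian in the sense of Alekseev, Malkin and Meinrenken \cite{AMM} (see \cite{Boa} for complex groups), and $\Phi_{ij}$ takes values in $G_i$.

For $\xi$ in the $(i,j)$-th summand of the Lie algebra of $H$, let $\xi_W(w)=\frac{d}{ds}e^{s\xi}w|_{s=0}$. We normalize the sign of $\omega_0$ so that the moment conditions in the two cases read
\begin{equation}\label{moment}
\iota(\xi_W)\omega_0=\tr(\xi\,d\Phi_{ij}),\qquad
\iota(\xi_W)\omega_0=\tfrac12\tr\big(\xi(\theta_{\Phi_{ij}}+\bar\theta_{\Phi_{ij}})\big).
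\end{equation}

Define $P_{ij}$ and $\cL$ by (\ref{partial}) and (\ref{L}), and put $\Phi=(P_{id_i})_i$. In the additive case $\Phi$ is the moment map of $G$ for the form $\omega=\omega_0$.

In the multiplicative case we use the fusion theorem \cite[\S6]{AMM}. It says that two equal factors of the group, with moment maps $A$ and $B$, may be replaced by their diagonal, with moment map $AB$, if $c(A,B)$ is added to the two-form. So $W$ is a quasi-Hamiltonian $G$-variety with moment map $\Phi$ and two-form
\begin{equation}\label{fusion}
\omega=\omega_0+\sum_{i,j}c(P_{i,j-1},\Phi_{ij}).
\end{equation}

Fix a central value $q$ of $\Phi$. Let $R\subset G$ be a reductive subgroup with normalizer $N(R)$. Let $U$ be an $N(R)$-stable open subset of $\Phi^{-1}(q)\cap W^R$ whose points have stabilizer exactly $R$. If $U$ is a principal $N(R)/R$-bundle over a connected variety $S$, we call $S$ a {\it stratum} of the reduced space.

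A stratum is smooth, and $\omega|_U$ is the pull-back of a symplectic form on $S$ (Lemma \ref{strata} in the Appendix). The symplectic leaves of GIT quotients of $\Phi^{-1}(q)$ are strata.

\subsection{Completeness of Manakov Integrals}
We need one condition on $W$.

\begin{itemize}
\item[(F)] Every subset of $W$ defined by fixing the characteristic polynomials of all the $\Phi_{ij}$ is a finite union of $H$-orbits.
\end{itemize}

\begin{theorem}\label{T2}
If $W$ satisfies {\rm (F)}, then $\cL$ is a Lagrangian complete commutative set on every stratum $S$, in both the additive and the multiplicative case.
\end{theorem}

\begin{proof}
Commutativity is Lemma \ref{comm} below. We first show that $\omega$ vanishes on every irreducible subvariety $Z\subset\Phi^{-1}(q)$ on which the functions $\cL$ are constant.

Put $F=\C(Z)$. Each pair $M=P_{ij}$, $A=P_{i,j-1}$ satisfies (\ref{const}), and the corresponding matrix $B$ of Theorem \ref{T1} is $\Phi_{ij}$. So all $\Phi_{ij}$ have constant characteristic polynomials on $Z$. By (F), after passing to a dense open subset, $Z$ lies in a single $H$-orbit.

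The restriction of $\omega_0$ to an $H$-orbit is determined by (\ref{moment}). Evaluating (\ref{moment}) on a second generating field $\eta_W$, we obtain the sum over $(i,j)$ of the forms (\ref{class}). Hence on $Z$
$$
\omega_0=\sum_{i,j}\varkappa(\Phi_{ij})\qquad\text{or}\qquad\omega_0=\sum_{i,j}\varpi(\Phi_{ij}).
$$
In the multiplicative case, (\ref{fusion}) and Theorem \ref{T1}(ii) give
\begin{align*}
\omega|_Z&=\sum_{i,j}\big(\varpi(\Phi_{ij})+c(P_{i,j-1},\Phi_{ij})\big)\\
&=\sum_{i,j}\big(\varpi(P_{ij})-\varpi(P_{i,j-1})\big)=\sum_i\varpi(P_{id_i})=0,
\end{align*}
because the Noether integrals $P_{id_i}=q_i$ are constant. In the additive case, Theorem \ref{T1}(i) gives $\omega|_Z=\sum_i\varkappa(P_{id_i})=0$ in the same way.

The coefficients in $\lambda$ of the functions (\ref{L}) define a morphism $\pi$ from $S$ to an affine space. Let $Y$ be an irreducible component of a fibre of $\pi$. Choose an irreducible component $Z$ of the preimage of $Y$ in $U$ which dominates $Y$. Since $\omega|_Z=0$, the smooth part of $Y$ is isotropic, and so $\dim Y\le\frac12\dim S$.

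On the other hand, commutativity gives $\dim\pi(S)\le\frac12\dim S$. Thus
$$
\dim Y\ge\dim S-\dim\pi(S)\ge\tfrac12\dim S.
$$
It follows that $\dim Y=\dim\pi(S)=\frac12\dim S$.
\end{proof}

\begin{lemma}\label{comm}
The functions $\cL$ Poisson commute on every stratum.
\end{lemma}

\begin{proof}
Fix $i,j,l$ and $\lambda\in\C$, and put
$$
A=P_{i,j-1},\quad B=\Phi_{ij},\quad M=P_{ij},\quad L=M+\lambda A,\quad f=\tfrac1l\tr L^l.
$$
Given matrix functions $\xi,\eta$ on $W$, let $X$ be the vector field generated by $\xi$ acting diagonally through the first $j-1$ copies of $G_i$ and by $\eta$ acting through the $j$-th copy. Along $X$ we have $\dot A=[\xi,A]$ and $\dot B=[\eta,B]$. The matrices $\Phi_{im}$ with $m>j$ and $\Phi_{i'm}$ with $i'\ne i$ do not move. If $G_i=SL(n_i)$, we let the traceless parts of $\xi$ and $\eta$ act; this changes none of the formulas below.

In the additive case take $\xi=(1+\lambda)L^{l-1}$ and $\eta=L^{l-1}$. Since $L=(1+\lambda)A+B$, we get $\iota(X)\omega=df$ and $\dot M=[L^{l-1},L]=0$.

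In the multiplicative case take $\xi=L^l$ and $\eta=L^{l-1}M$. From $L=A(B+\lambda)$ we get $dL=\bar\theta_AL+M\theta_B$, so
$$
df=\tr(\xi\bar\theta_A)+\tr(\eta\theta_B).
$$
We also have $A^{-1}\xi A-B\eta B^{-1}=\lambda L^{l-1}A=\xi-\eta$. Therefore
\begin{equation}\label{AB}
\theta_A(X)=A^{-1}\xi A-\xi=B\eta B^{-1}-\eta=-\bar\theta_B(X),
\end{equation}
which means that $\dot M=0$.

Let $\omega'$ be the form obtained by fusing only the first $j-1$ copies of $G_i$. Its moment condition and (\ref{AB}) give
\begin{align*}
\iota(X)\omega'&=\tfrac12\tr\big(\xi(\bar\theta_A+\theta_A)\big)+\tfrac12\tr\big(\eta(\theta_B+\bar\theta_B)\big),\\
\iota(X)c(A,B)&=\tfrac12\tr\big(\xi(\bar\theta_A-\theta_A)\big)+\tfrac12\tr\big(\eta(\theta_B-\bar\theta_B)\big).
\end{align*}
The remaining terms of (\ref{fusion}) involve only matrices that are constant along $X$. Hence again $\iota(X)\omega=df$.

In both cases $X$ is $G$-invariant and preserves $\Phi$. So it is tangent to $U$ and projects to the Hamiltonian field of $f$ on $S$. Moreover $\dot M=0$, $\dot A=[\xi,A]$ and $[\xi,L]=0$. For $\nu\ne\lambda$ this yields a Lax equation of Manakov type:
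$$
\frac{d}{ds}(M+\nu A)=\nu[\xi,A]=\frac{\nu}{\nu-\lambda}\,[\xi,M+\nu A].
$$
Thus $f$ commutes with all $\tr(M+\nu A)^m$, the case $\nu=\lambda$ following by continuity.

Finally, $X$ preserves $P_{im}$ for $m\ge j$ and all $P_{i'm}$ for $i'\ne i$. So $f$ commutes with the integrals of the later pencils at the vertex $i$ and with those of all other vertices. This covers all pairs of functions in $\cL$.
\end{proof}

\section{Examples: Quiver Varieties and Character Varieties}

Condition (F) is preserved by direct products of the pairs $(W,H)$. So it is enough to check it for one edge of a graph at a time.

\subsection{Quiver Varieties}

\begin{theorem}\label{T3}
Let $\mathfrak M$ be a Nakajima quiver variety or a multiplicative quiver variety, for any quiver, dimension vector, parameters $q_i$ and stability character. Then {\rm(\ref{L})} is a Lagrangian complete commutative set on every symplectic leaf of $\mathfrak M$.
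\end{theorem}

\begin{proof}
For an arrow $\alpha:i\to i'$, the pairs $(x,y)$ form a Hamiltonian $GL(n_{i'})\times GL(n_i)$-variety with moment map $(xy,-yx)$. The open subset $\det(1+xy)\ne0$ is quasi-Hamiltonian with moment map $(1+xy,(1+yx)^{-1})$ \cite{VdB,Ya}. The two factors of the group are kept distinct even when $\alpha$ is a loop. Let $W$ be the product of these varieties over all arrows. By definition, $\mathfrak M$ is a GIT quotient of $\Phi^{-1}(q)\subset W$.

A pair $(x,y)$ is a representation of the cyclic quiver with two vertices. It is the direct sum of a part on which $x$ and $y$ are invertible and a part on which they are nilpotent. The first part is determined by the Jordan form of $xy$. The second is a sum of strings, each determined by its length and its initial vertex. So only finitely many orbits have a given characteristic polynomial of $xy$. Thus (F) holds, and Theorem \ref{T2} applies.
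\end{proof}

As an illustration, take the framed quiver with two loops:
$$
[x_1,y_1]+[x_2,y_2]+vw=q\ne0,\qquad x_r,y_r\in\gl(n),\quad v\in\C^n,\quad w\in(\C^n)^*.
$$
The quotient by $GL(n)$ is smooth of dimension $2n^2+2n$. The integrals come from the pencils spanned by consecutive terms of the sequence
$$
0,\quad x_1y_1,\quad[x_1,y_1],\quad[x_1,y_1]+x_2y_2,\quad[x_1,y_1]+[x_2,y_2],\quad q.
$$
By Theorem \ref{T3}, exactly $n^2+n$ of them are independent.

\subsection{Character Varieties}
Choose a pants decomposition of $\Sigma$. In each pair of pants choose boundary loops $a,b,c$ with $abc=1$. For a representation $\rho$, consider the functions
\begin{equation}\label{pants}
\tr\big(\rho(ab)+\lambda\rho(a)\big)^l,\qquad 1\le l\le n,\quad\lambda\in\C.
\end{equation}

\begin{theorem}\label{T4}
Let $G_0$ be $GL(n)$ or $SL(n)$. The functions {\rm(\ref{pants})}, taken over all pairs of pants, form a Lagrangian complete commutative set on every symplectic leaf of $\Hom(\pi_1\Sigma,G_0)/\!/G_0$.
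\end{theorem}

\begin{corollary}\label{closed}
Let $\Sigma$ be closed of genus $g\ge2$, let $\mathfrak X$ be its $SL(n)$ character variety, and put $N=(g-1)(n^2-1)$. Take the following functions:
\begin{itemize}
\item $\tr\rho(\gamma)^l$ with $1\le l\le n-1$, for each of the $3g-3$ cutting curves $\gamma$;
\item the coefficient of $\lambda^m$ in {\rm(\ref{pants})} with $0<m<l<n$, for each of the $2g-2$ pairs of pants.
\end{itemize}
These $N$ functions commute and define a flat morphism $\mathfrak X\to\C^N$. Every component of every fibre is the closure of a Lagrangian subvariety of the space of irreducible representations.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{T4}]
Fix arbitrary boundary classes $C_1,\dots,C_k$. Let $W$ be the product of these classes and of one copy of the double $G_0\times G_0$ for each cutting curve. The double is the quasi-Hamiltonian $G_0\times G_0$-variety of an annulus. Its action and moment map are
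$$
(h_1,h_2)(u,v)=(h_1uh_2^{-1},h_2vh_1^{-1}),\qquad (u,v)\mapsto(uv,u^{-1}v^{-1}).
$$
Let $i$ run over the pairs of pants, with $G_i=G_0$ and $d_i=3$. The matrices $\Phi_{i1},\Phi_{i2},\Phi_{i3}$ are the moment components at the three boundary circles of the $i$-th pair of pants.

Fusing three circles and reducing at the identity glues in a pair of pants. By the gluing theorem \cite[\S9]{AMM}, \cite{Boa}, the $G$-orbits in $\Phi^{-1}(1)$ are therefore the classes of representations with boundary monodromies in $C_1,\dots,C_k$. The reduced form is the Atiyah--Bott--Goldman form, up to normalization. The leaves are strata, as explained in the Appendix.

Each $C_r$ is a single orbit, and the orbits of the double correspond to the conjugacy classes of $uv$. So (F) holds, and Theorem \ref{T2} applies.

It remains to identify $\cL$. We have $P_{i1}=\rho(a)$, $P_{i2}=\rho(ab)$ and $P_{i3}=1$. The pencil with $j=2$ gives (\ref{pants}). The other two pencils give only traces of powers of $\rho(a)$ and $\rho(ab)$, which are already coefficients of (\ref{pants}).
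\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
The number of functions is
$$
(3g-3)(n-1)+(2g-2)\frac{(n-1)(n-2)}2=N.
$$
Since $\det(\rho(ab)+\lambda\rho(a))=\det(\rho(b)+\lambda)$, Newton's identities show that they generate the same algebra as the functions (\ref{pants}).

The variety $\mathfrak X$ is irreducible of dimension $2N$, and the irreducible representations form a dense open leaf \cite{RBC}. So each component of a fibre has dimension at least $N$. By Theorem \ref{T4}, a fibre meets the open leaf in a Lagrangian subvariety and meets each of the finitely many other leaves in dimension less than $N$. This proves the statement about the fibres.

Finally, $\mathfrak X$ has symplectic singularities \cite{BS2}, so it is Cohen--Macaulay. A morphism from a Cohen--Macaulay variety to a smooth variety is flat if all its fibres have the expected dimension.
\end{proof}

For $n=2$ this is Goldman's system. Put $M=\rho(ab)$ and $A=\rho(a)$. For $n=3$, each pair of pants contributes the additional integral $\tr(MA)$. For $n=4$, it contributes $\tr(MA)$, $\tr(M^2A)$ and $\tr(MA^2)$.

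\begin{remark}
The results concern complex varieties. The functions of Corollary \ref{closed} are real on representations in $SL(n,\mathbb R)$, so they also give a real integrable system on the absolutely irreducible ones. On representations in $SU(n)$, $n\ge3$, they are complex valued, and we do not obtain a real integrable system there. We make no claim about character varieties of groups outside type $A$.
\end{remark}

\section*{Appendix: Strata of Singular Reductions}

The following fact is standard; for compact groups and Hamiltonian actions it is due to Sjamaar and Lerman \cite{SL}. We include the argument so as to cover both cases of Section 3.

\begin{lemma}\label{strata}
A stratum $S$ is smooth, and $\omega|_U$ is the pull-back of a symplectic form on $S$.
\end{lemma}

\begin{proof}
Since $R$ is reductive, $W^R$ is smooth, with tangent spaces $(T_wW)^R$. At any point $w$, the image of $d\Phi$ is the orthogonal complement $\g_w^\perp$ of the isotropy algebra. In the multiplicative case we identify tangent spaces of $G$ with $\g$ by left translation; see \cite[\S4]{AMM}.

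At the points of $W^R$ near $U$, the algebra $\g_w$ is the Lie algebra $\mathfrak r$ of $R$. So $\Phi|_{W^R}$ has constant rank $\dim(\mathfrak r^\perp)^R$ there. Hence $U$ is smooth, $T_wU=(\ker d\Phi)^R$, and $S$ is smooth.

Let $w\in U$. Since $\Phi(w)$ is central, $\omega$ is nondegenerate at $w$, and $\ker d\Phi$ is the skew-orthogonal complement of $\g\cdot w$. Therefore $\ker d\Phi/\g\cdot w$ is a symplectic $R$-module, and its $R$-fixed part is symplectic. This fixed part is the tangent space of $S$, because $(\g\cdot w)^R=\g^R\cdot w$ is the tangent space of the $N(R)$-orbit.

The form $\omega|_U$ is invariant. It is also closed, since $d\omega$ is zero or is pulled back by $\Phi$. So it descends to a symplectic form on $S$.
\end{proof}

Luna's slice theorem \cite{Lu} implies the following. The quotient of a smooth affine $G$-variety is partitioned into finitely many locally closed pieces, according to the conjugacy class of the stabilizer $R$ of the closed orbit. The points with closed orbit and stabilizer $R$ form an open subset of the $R$-fixed locus, and this subset is a principal $N(R)/R$-bundle over the corresponding piece.

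For quiver varieties we apply this to the invariant affine open sets that cover the semistable locus of $W$. For character varieties we apply it to the affine variety obtained from $W$ by replacing each class $C_r$ with $G_0$. Intersecting with $\Phi^{-1}(q)\subset W$ and taking connected components of the base, we obtain strata in the sense of Section 3. Hamiltonian fields of invariant functions are $R$-invariant and preserve $\Phi$, so they are tangent to $U$. Hence these strata are exactly the symplectic leaves (compare \cite{BS1,BS2}).

\begin{thebibliography}{99}

\bibitem{Al} A. Yu. Alekseev, Integrability in the Hamiltonian Chern--Simons theory, St. Petersburg Math. J. 6 (1995).

\bibitem{AMM} A. Alekseev, A. Malkin, E. Meinrenken, Lie group valued moment maps, J. Differential Geom. 48 (1998).

\bibitem{AR} S. Arthamonov, N. Reshetikhin, Superintegrable systems on moduli spaces of flat connections, Comm. Math. Phys. 386 (2021).

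\bibitem{BKV} D. Baraglia, M. Kamgarpour, R. Varma, Complete integrability of the parahoric Hitchin system, Int. Math. Res. Not. (2019).

\bibitem{BS1} G. Bellamy, T. Schedler, Symplectic resolutions of quiver varieties, Selecta Math. 27 (2021).

\bibitem{BS2} G. Bellamy, T. Schedler, Symplectic resolutions of character varieties, Geom. Topol. 27 (2023).

\bibitem{Boa} P. Boalch, Geometry and braiding of Stokes data; fission and wild character varieties, Ann. of Math. 179 (2014).

\bibitem{Bol} A. V. Bolsinov, Compatible Poisson brackets on Lie algebras and the completeness of families of functions in involution, Math. USSR-Izv. 38 (1992).

\bibitem{CF} O. Chalykh, M. Fairon, Multiplicative quiver varieties and generalised Ruijsenaars--Schneider models, J. Geom. Phys. 121 (2017).

\bibitem{CS} O. Chalykh, A. Silantyev, KP hierarchy for the cyclic quiver, J. Math. Phys. 58 (2017).

\bibitem{CB} W. Crawley-Boevey, Geometry of the moment map for representations of quivers, Compositio Math. 126 (2001).

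\bibitem{CBS} W. Crawley-Boevey, P. Shaw, Multiplicative preprojective algebras, middle convolution and the Deligne--Simpson problem, Adv. Math. 201 (2006).

\bibitem{DGJ} V. Dragovi\'c, B. Gaji\'c, B. Jovanovi\'c, Singular Manakov flows and geodesic flows on homogeneous spaces, arXiv preprint (January 2009); Transform. Groups 14 (2009).

\bibitem{Fa} M. Fairon, Integrable systems on multiplicative quiver varieties from cyclic quivers, arXiv preprint (2021).

\bibitem{FM} G. Falqui, F. Musso, Gaudin models and bending flows: a geometrical point of view, J. Phys. A 36 (2003).

\bibitem{FR} J. Fisher, S. Rayan, Hyperpolygons and Hitchin systems, Int. Math. Res. Not. (2016).

\bibitem{FG} V. Fock, A. Goncharov, Moduli spaces of local systems and higher Teichm\"uller theory, Publ. Math. IH\'ES 103 (2006).

\bibitem{Gi} V. Ginzburg, The global nilpotent variety is Lagrangian, Duke Math. J. 109 (2001).

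\bibitem{Go} W. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. 85 (1986).

\bibitem{GK} A. Goncharov, R. Kenyon, Dimers and cluster integrable systems, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013).

\bibitem{KM} M. Kapovich, J. Millson, The symplectic geometry of polygons in Euclidean space, J. Differential Geom. 44 (1996).

\bibitem{KO} R. Kenyon, N. Ovenhouse, Eigenvalues of matrix products, arXiv preprint (2024).

\bibitem{Lu} D. Luna, Slices \'etales, M\'em. Soc. Math. France 33 (1973).

\bibitem{Ma} S. V. Manakov, Note on the integration of Euler's equations of the dynamics of an $n$-dimensional rigid body, Funct. Anal. Appl. 10 (1976).

\bibitem{Mi} J. Milnor, Introduction to Algebraic $K$-Theory, Ann. of Math. Studies 72, Princeton, 1971.

\bibitem{Na} H. Nakajima, Instantons on ALE spaces, quiver varieties, and Kac--Moody algebras, Duke Math. J. 76 (1994).

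\bibitem{Ne} N. Nekrasov, Infinite-dimensional algebras, many-body systems and gauge theories, in: Moscow Seminar in Mathematical Physics, Amer. Math. Soc. Transl. Ser. 2, 191 (1999).

\bibitem{RBC} A. S. Rapinchuk, V. V. Benyash-Krivetz, V. I. Chernousov, Representation varieties of the fundamental groups of compact orientable surfaces, Israel J. Math. 93 (1996).

\bibitem{RS} S. Rayan, L. Schaposnik, Moduli spaces of generalized hyperpolygons, Q. J. Math. 72 (2021).

\bibitem{SL} R. Sjamaar, E. Lerman, Stratified symplectic spaces and reduction, Ann. of Math. 134 (1991).

\bibitem{SWW} X. Su, B. Wang, X. Wen, Parabolic Hitchin maps and their generic fibers, Math. Z. 301 (2022).

\bibitem{VdB} M. Van den Bergh, Non-commutative quasi-Hamiltonian spaces, Contemp. Math. 450 (2008).

\bibitem{Ya} D. Yamakawa, Geometry of multiplicative preprojective algebra, Int. Math. Res. Pap. (2008).

\end{thebibliography}

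\end{document}
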